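\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cs}{{$C^*$-algebra}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\Free}{\operatorname{Free}}

\title[Purely infinite crossed products without comparison]{Purely infinite crossed products without dynamical comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every countable acylindrically hyperbolic group has free minimal actions on the Cantor set that fail dynamical comparison. This covers all non-elementary hyperbolic groups, including those with property (T), as well as mapping class groups of closed surfaces and $\mathrm{Out}(F_n)$.

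The action can be chosen so that the reduced crossed product is simple and purely infinite, although no sufficiently small non-empty clopen set is paradoxical. It can also be chosen to have invariant measures, together with a clopen set of measure close to $0$ that cannot be cut into clopen pieces and moved into a clopen set of measure close to $1$. For all these groups this answers two questions of R\o rdam and Sierakowski in the negative.
\end{abstract}

\maketitle

\section{Introduction}

A group acting on a compact space moves sets around, and the crossed product records each such movement as a partial isometry. Comparison of sets in the dynamical system thus implies comparison of projections in the \Cs. Much of the structure theory of crossed products uses this implication, and one would like to know when the comparison of sets that it requires is available.

The action of a countable group $G$ on $\beta G$ is the model case. R\o rdam and Sierakowski proved that a subset $E$ of $G$ is paradoxical exactly when $1_E$ is properly infinite in the Roe algebra, \cite[Proposition 5.5]{RS}. For an essentially free action of an exact group on the Cantor set they showed that the crossed product is purely infinite if all clopen sets are paradoxical. They obtained the converse under the hypothesis that the type semigroup of the action is almost unperforated, \cite[Theorem 5.4]{RS}. They asked to what extent this hypothesis is satisfied, and whether a clopen set with a properly infinite indicator function must be paradoxical. We consider the second question for decompositions into open pieces.

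For minimal actions on the Cantor set, almost unperforation is equivalent to Kerr's \emph{dynamical comparison}, see \cite{Kerr,ABBL}. This property has been established under amenability assumptions of increasing generality. Gardella, Geffen, Kranz and Naryshkin, \cite{GGKN}, proved it for amenable minimal actions of a class of groups that contains the non-elementary hyperbolic groups. Glasner and Liu, \cite{GL}, proved it for all Cantor actions of infinite amenable groups, and Elek and Tim\'ar, \cite{ET}, for minimal Cantor actions with a topologically amenable orbit relation.

In the negative direction, Ara and Exel, \cite{AE}, used separated graphs to construct actions of free groups whose type semigroups are not almost unperforated. These actions have a fixed point. The work closest to ours is that of Boldrini and Prasad, \cite{BP}, who found topologically free minimal actions of $F_\infty$ without comparison, both with and without invariant measures. They also found minimal actions of $\bigoplus_\N F_\infty$ without comparison whose crossed products are purely infinite. There, simplicity of the crossed product comes from $C^*$-simplicity of the group. Their method starts from a perforated monoid and produces the group together with the action, as a generic subgroup of a large automorphism group.

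Here the group is given in advance. We show that \emph{every} countable acylindrically hyperbolic group $G$ has \emph{free} minimal actions on the Cantor set $X$ without comparison (Theorem~\ref{thm:main}). One such action has a simple purely infinite crossed product $C(X)\rtimes_r G$, while no sufficiently small clopen set is equidecomposable with a proper subset of itself. For each $\varepsilon>0$ another one has invariant measures, and clopen sets $V$ and $U$ with $\mu(V)<\varepsilon$ and $\mu(U)>1-\varepsilon$ for every invariant probability measure $\mu$, such that $V$ is not subequivalent to $U$. The theorem applies to free groups of finite rank at least two and to hyperbolic surface groups. It also applies to infinite hyperbolic groups with property (T), for which no example can be obtained from a free quotient of a subgroup of finite index.

The proof combines two results from other fields. The first is Sun's Cohen--Lyndon theorem, \cite{Sun}, for the Dehn fillings of Dahmani, Guirardel and Osin, \cite{DGO}. It provides a free normal subgroup $N$ of $G$ with a basis of conjugates of finitely many elements. We restrict a given equidecomposition to a single $N$-orbit. The target set then splits into one summand for each coset of $N$, and each summand is sparse along one of the basis elements. The second result is a lemma of Marks, \cite{Marks}, proved with Borel determinacy. It implies that summands belonging to different basis elements cannot help each other, however many there are. This is reminiscent of the infinite sum of line bundles that dominates no trivial bundle in R\o rdam's example \cite{Ror}.

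Sections~\ref{sec:notations} and \ref{sec:obstruction} contain this argument. In Section~\ref{sec:minimal} we make the action minimal, and in Section~\ref{sec:pi} we show that the obstruction disappears in the reduced crossed product. The group theory enters only in Section~\ref{sec:ah}.

\section{Notations and a preliminary result}\label{sec:notations}

All groups are countable and discrete, with neutral element $e$. A \emph{$G$-space} is a non-empty, compact, totally disconnected Hausdorff space on which $G$ acts by homeomorphisms. It is a \emph{Cantor $G$-space} if it is homeomorphic to the Cantor set. We write $g.x$ for the action on points, and $(g.f)(x)=f(g^{-1}.x)$ for functions.

Let $S(X,G)$ be the type semigroup of the $G$-space $X$, formed from clopen sets as in \cite[Section 5]{RS}. We only need its order. For clopen sets $V_l$ and $U_j$ one has
$$[V_1]+\dots+[V_L]\le [U_1]+\dots+[U_k]$$
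if each $V_l$ can be partitioned into finitely many clopen pieces, and each piece can be assigned an index $j$ and translated into $U_j$, so that pieces with the same index have disjoint translates. The semigroup is \emph{almost unperforated} if $(n+1)a\le nb$ implies $a\le b$. If $X$ is minimal and $U$ is non-empty, then $[X]\le n[U]$ for some $n$. A minimal $G$-space has \emph{comparison} if $[V]\le[U]$ whenever $U$ and $V$ are non-empty clopen sets with $\mu(V)<\mu(U)$ for all invariant probability measures $\mu$. This condition on $U$ and $V$ is vacuous when there are no such measures.

A non-empty clopen set $U$ is \emph{paradoxical} if $2[U]\le[U]$. By compactness this is the same as being $(G,\tau_X)$-paradoxical in the sense of \cite[Definition 4.2]{RS}. We call $U$ \emph{finite} if $[U]+[U']\le[U]$ forces $U'=\emptyset$. A finite set is neither paradoxical nor equidecomposable with a proper clopen subset of itself.

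A \emph{window} is a finite symmetric subset $W$ of $G$ that contains $e$. A set $M$ is \emph{$W$-separated} if $w.M\cap M=\emptyset$ for all $w\in W\setminus\{e\}$. A \emph{$W$-colouring} of a set $B$ is a map $c\colon B\to\{1,\dots,|W|\}$ such that $c(w.x)\ne c(x)$ whenever $w\in W\setminus\{e\}$ and both $x$ and $w.x$ lie in $B$.

\begin{lemma}\label{lm:greedy}
Let $X$ be a $G$-space, and let $W$ be a window such that no element of $W\setminus\{e\}$ has a fixed point in $X$. Let $B\subseteq X$ be clopen.
\begin{enumerate}
\item There is a $W$-separated clopen set $M\subseteq B$ with $B\subseteq W.M$.
\item Every continuous $W$-colouring of $B$ extends to a continuous $W$-colouring of $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By compactness, $X$ can be partitioned into $W$-separated clopen sets $C_1,\dots,C_q$. For (i), put $M_0=\emptyset$ and $M_i=M_{i-1}\cup\big((B\cap C_i)\setminus W.M_{i-1}\big)$, and take $M=M_q$. For (ii), go through $C_1,\dots,C_q$ in turn. Give each uncoloured point $x\in C_i$ the least colour not yet used at any of the points $w.x$, $w\in W\setminus\{e\}$. These points lie outside $C_i$, and they exclude at most $|W|-1$ colours. At each stage the coloured set is clopen and the colouring is locally constant.
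\end{proof}

For a window $W$, let $Z(W)$ be the space of all $W$-colourings of $G$, where $G$ acts on itself by left multiplication. It is compact in the product topology, and $G$ acts on it by $(h.z)(g)=z(gh)$. No element of $W\setminus\{e\}$ has a fixed point in $Z(W)$. If $G$ acts on a set $\Omega$ and $c$ is a $W$-colouring of $\Omega$, then
\begin{equation}\label{eq:coding}
\omega\mapsto\big(g\mapsto c(g.\omega)\big)
\end{equation}
is an equivariant map from $\Omega$ to $Z(W)$. It is continuous, or Borel, if $c$ is.

\begin{lemma}\label{lm:borel}
Let $\Gamma$ be a subgroup of $G$ with a free Borel action on a standard Borel space $\Omega$. For each window $W$ there is a $\Gamma$-equivariant Borel map $\Omega\to Z(W)$. In particular, $Z(W)$ is non-empty and has a $G$-invariant probability measure.
\end{lemma}

\begin{proof}
The induced space $G\times_\Gamma\Omega$ is a countable disjoint union of copies of $\Omega$, and $G$ acts freely on it. The Borel graph joining $x$ to $w.x$, for $w\in W\setminus\{e\}$, has degree $|W|-1$. It therefore has a proper Borel colouring with $|W|$ colours, by \cite[Proposition 4.6]{KST}. Restrict the map \eqref{eq:coding} to $\Omega$. For the last claim take $\Gamma=G$, let $\Omega$ be the free part of the shift on $[0,1]^G$, and push forward the product measure.
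\end{proof}

Let $\Free(\N^\Gamma)$ be the set of points with trivial stabilizer for the shift action of $\Gamma$ on $\N^\Gamma$. We shall use the following result, \cite[Lemma 2.1]{Marks}.

\begin{theorem}[Marks]\label{thm:marks}
Let $\Gamma$ and $\Delta$ be countable groups, and let $A$ be a Borel subset of $\Free(\N^{\Gamma*\Delta})$. Then there is a continuous $\Gamma$-equivariant map from $\Free(\N^\Gamma)$ into $A$, or there is a continuous $\Delta$-equivariant map from $\Free(\N^\Delta)$ into $\Free(\N^{\Gamma*\Delta})\setminus A$.
\end{theorem}

\begin{proposition}\label{prop:cover}
Suppose that $x_1,\dots,x_r\in G$ freely generate a free subgroup, and that $Z(W)$ is covered by Borel sets $A_1,\dots,A_r$. Then for some $l$ there is an $x_l$-invariant Borel probability measure $\mu$ on $Z(W)$ with $\mu(A_l)=1$.
\end{proposition}

\begin{proof}
Put $\Gamma=\langle x_1,\dots,x_r\rangle$. Lemma~\ref{lm:borel} gives a $\Gamma$-equivariant Borel map $\varphi\colon\Free(\N^\Gamma)\to Z(W)$. We claim that for some $l$ there is an $x_l$-equivariant Borel map from $\Free(\N^{\langle x_l\rangle})$ into $A_l$.

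This is clear if $r=1$. Otherwise apply Theorem~\ref{thm:marks} to $\Gamma=\langle x_1\rangle*\Delta$, where $\Delta=\langle x_2,\dots,x_r\rangle$, and to the set $\varphi^{-1}(A_1)$. In the first alternative the claim holds with $l=1$. In the second we obtain a $\Delta$-equivariant Borel map from $\Free(\N^\Delta)$ into $A_2\cup\dots\cup A_r$, and we repeat the argument with this map in place of $\varphi$.

A non-trivial Bernoulli measure on $\N^{\Z}$ is invariant and concentrated on the free part. Its image under the map in the claim is the required measure.
\end{proof}

\section{An obstruction to equidecomposability}\label{sec:obstruction}

We now isolate the property of the group on which the construction rests. The name refers to \cite{CL}.

\begin{definition}\label{def:CL}
Let $d_1,\dots,d_k\in G$, let $N$ be their normal closure, and let $m\ge 1$. We call $(d_1,\dots,d_k)$ a \emph{Cohen--Lyndon system of multiplicity $m$} if $N$ is a free group with a basis $\cB$, and there is a transversal $T$ for $N$ in $G$ such that
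$$(j,t)\mapsto td_jt^{-1}$$
is an at most $m$-to-one map from $\{1,\dots,k\}\times T$ into $\cB$. A subset $U$ of a $G$-space is \emph{$d_j$-thin} if the sets $U,\ d_j.U,\ \dots,\ d_j^m.U$ are pairwise disjoint.
\end{definition}

For example, in the free group on $a$ and $b$ the element $a$ forms a Cohen--Lyndon system of multiplicity one, with $T=\langle b\rangle$.

In this section and the next two we fix a Cohen--Lyndon system and keep the notation of Definition~\ref{def:CL}. We regard $G/N$-spaces as $G$-spaces on which $N$ acts trivially.

\begin{proposition}\label{prop:obstruction}
Let $Y$ be a $G/N$-space, let $W$ be a window in $G$, and put $Z=Z(W)$. For $j=1,\dots,k$, let $U_j$ be a $d_j$-thin clopen subset of $Y\times Z$. Then
$$[V\times Z]\not\le[U_1]+\dots+[U_k]$$
in $S(Y\times Z,G)$ for every non-empty clopen set $V\subseteq Y$.
\end{proposition}

\begin{proof}
Suppose that the inequality holds. Then there are a finite clopen partition $(A_i)$ of $V\times Z$, elements $g_i\in G$, and indices $j(i)$, such that for each $j$ the sets $g_i.A_i$ with $j(i)=j$ are pairwise disjoint subsets of $U_j$. Write $g_i=t_i^{-1}n_i$ with $t_i\in T$ and $n_i\in N$. Let $P$ be the finite set of pairs $(j(i),t_i)$.

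Fix $y\in V$, and define clopen subsets of $Z$ by
$$B_i=\{z:(y,z)\in A_i\},\qquad U_{j,t}=\{z:t^{-1}.(y,z)\in U_j\}.$$
The sets $B_i$ partition $Z$. Since $N$ fixes $y$, we have $g_i.(y,z)=t_i^{-1}.(y,n_i.z)$. Hence, for each $(j,t)\in P$, the sets $n_i.B_i$ with $(j(i),t_i)=(j,t)$ are pairwise disjoint subsets of $U_{j,t}$. This gives
\begin{equation}\label{eq:layers}
\sum_i n_i.1_{B_i}\le\sum_{(j,t)\in P}1_{U_{j,t}}.
\end{equation}

Choose distinct $x_1,\dots,x_r\in\cB$ such that every $n_i$ lies in $\Gamma=\langle x_1,\dots,x_r\rangle$, and such that $td_jt^{-1}$ is one of the $x_l$ for every $(j,t)\in P$. For $n\in\Gamma$ and $f\in C(Z,\Z)$, induction on the word length of $n$ shows that $n.f-f$ is a sum of functions of the form $x_l.f'-f'$ with $f'\in C(Z,\Z)$. As $\sum_i1_{B_i}=1$, there are $f_1,\dots,f_r\in C(Z,\Z)$ with
\begin{equation}\label{eq:cobound}
\sum_i n_i.1_{B_i}=1+\sum_{l=1}^r(x_l.f_l-f_l).
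\end{equation}
Let $P_l$ be the set of $(j,t)\in P$ with $td_jt^{-1}=x_l$, and put
$$h_l=\sum_{(j,t)\in P_l}1_{U_{j,t}}-(x_l.f_l-f_l).$$
By \eqref{eq:layers} and \eqref{eq:cobound} we have $h_1+\dots+h_r\ge1$. The functions $h_l$ take integer values, so the sets $\{h_l\ge1\}$ cover $Z$. Proposition~\ref{prop:cover} now yields an index $l$ and an $x_l$-invariant probability measure $\mu$ on $Z$ with $\int h_l\,d\mu\ge1$.

On the other hand, if $(j,t)\in P_l$ and $z\in U_{j,t}$, then
$$t^{-1}.(y,x_l^p.z)=t^{-1}x_l^p.(y,z)=d_j^pt^{-1}.(y,z)\in d_j^p.U_j$$
for every integer $p$. Since $U_j$ is $d_j$-thin, the sets $x_l^p.U_{j,t}$, $0\le p\le m$, are pairwise disjoint. Therefore $\mu(U_{j,t})\le1/(m+1)$. The function $x_l.f_l-f_l$ has integral zero, and $|P_l|\le m$. Thus
$$\int h_l\,d\mu\le\frac{m}{m+1}<1,$$
a contradiction.
\end{proof}

\section{Free minimal actions on the Cantor set}\label{sec:minimal}

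The spaces $Y\times Z(W)$ need not be minimal, and the obstruction need not survive the passage to a minimal subset. We shall instead take an inverse limit of these spaces. The connecting maps write prescribed patterns around a separated set of markers. This is a familiar way of forcing minimality, see for example \cite{FT}. The point here is that each stage of the limit is still a full space $Y\times Z(W)$.

Throughout this section $Y$ is a free minimal Cantor $G/N$-space.

\begin{lemma}\label{lm:plant}
Let $W$ be a window, and let $O_1,\dots,O_p$ be non-empty open subsets of $Y\times Z(W)$. There is a window $E$ with the following property. For each window $W'\supseteq E$ there are a continuous equivariant map
$$\psi\colon Y\times Z(W')\to Y\times Z(W)$$
that preserves the first coordinate, and non-empty clopen sets $V_1,\dots,V_p\subseteq Y$, such that $V_i\times Z(W')\subseteq N.\psi^{-1}(O_i)$ for all $i$.
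\end{lemma}

\begin{proof}
Choose a window $F$, colourings $z_i\in Z(W)$, and non-empty clopen sets $V_i'\subseteq Y$, such that $O_i$ contains every $(y,z)$ with $y\in V_i'$ and $z|_F=z_i|_F$. Put $E=FWF$.

As $Y$ has no isolated points, we can choose $y_i\in V_i'$ with $y_{i'}\notin E.y_i$ for $i\ne i'$. Since $G/N$ acts freely, $g.y_i\ne y_i$ for $g\in E\setminus N$. Hence there are clopen neighbourhoods $V_i\subseteq V_i'$ of $y_i$ such that
\begin{equation}\label{eq:apart}
g\in E,\quad g.V_i\cap V_{i'}\ne\emptyset\quad\Longrightarrow\quad i=i'\ \text{ and }\ g\in N.
\end{equation}

Let $W'\supseteq E$ be a window, and put $X'=Y\times Z(W')$. By Lemma~\ref{lm:greedy}(i) there are $(E\cap N)$-separated clopen sets $M_i\subseteq V_i\times Z(W')$ with
$$V_i\times Z(W')\subseteq(E\cap N).M_i.$$
By \eqref{eq:apart} the sets $M_i$ are pairwise disjoint, and their union $M$ is $E$-separated. Define $c$ on the clopen set $F.M$ by
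$$c(f.x)=z_i(f),\qquad f\in F,\ x\in M_i.$$
Suppose that $wf.x=f'.x'$, where $w\in W$, $f,f'\in F$ and $x,x'\in M$. Then $f'^{-1}wf$ lies in $E$ and maps $x$ to $x'$, so $f'=wf$ and $x=x'$. Taking $w=e$ shows that $c$ is well defined and continuous. Taking $w\ne e$ shows that $c$ is a $W$-colouring, because each $z_i$ is one.

Extend $c$ to a continuous $W$-colouring of $X'$ by Lemma~\ref{lm:greedy}(ii). Let $\psi$ preserve the first coordinate, and let its second coordinate be the map \eqref{eq:coding}. Then $\psi(M_i)\subseteq O_i$, which proves the lemma.
\end{proof}

\begin{theorem}\label{thm:extension}
There are a free minimal Cantor $G$-space $X$ and a continuous equivariant surjection $\pi\colon X\to Y$ with the following properties, where $\widetilde V=\pi^{-1}(V)$ for $V\subseteq Y$.
\begin{enumerate}
\item For each non-empty open set $U\subseteq X$ there is a non-empty clopen set $V\subseteq Y$ with $\widetilde V\subseteq N.U$.
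\item $X$ has an invariant probability measure if and only if $Y$ has one.
\item If $U_j\subseteq X$ is clopen and $d_j$-thin for $j=1,\dots,k$, then
$$[\widetilde V]\not\le[U_1]+\dots+[U_k]$$
in $S(X,G)$ for every non-empty clopen set $V\subseteq Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct increasing windows $W_n$ with union $G$, spaces $X_n=Y\times Z(W_n)$ with compatible metrics, and continuous equivariant maps $\psi_n\colon X_{n+1}\to X_n$ that preserve the first coordinate. Start with $W_1=\{e\}$. Given $X_1,\dots,X_n$ and the maps between them, choose a finite partition $\cP_n$ of $X_n$ into non-empty clopen sets whose images in $X_1,\dots,X_n$ all have diameter less than $1/n$. Apply Lemma~\ref{lm:plant} to the members of $\cP_n$ to obtain $W_{n+1}$ and $\psi_n$. We may take $W_{n+1}$ to contain $W_n$ and the first $n$ elements in a fixed enumeration of $G$.

Let $X$ be the inverse limit, with coordinate maps $\pi_n\colon X\to X_n$, and let $\pi\colon X\to Y$ be the common first coordinate. Each fibre of $\pi$ is an inverse limit of non-empty compact spaces, so $\pi$ is surjective. The action on $X$ is free, because an element of $W_n\setminus\{e\}$ has no fixed point in $X_n$.

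(i). A non-empty open set $U$ contains $\pi_n^{-1}(O)$ for some $n$ and some $O\in\cP_n$. By the choice of $\psi_n$ there is a non-empty clopen set $V\subseteq Y$ with $V\times Z(W_{n+1})\subseteq N.\psi_n^{-1}(O)$. Taking preimages under $\pi_{n+1}$ gives $\widetilde V\subseteq N.U$.

As $Y$ is minimal, it follows from (i) that $G.U=X$. Thus $X$ is minimal. It is also infinite, metrizable and totally disconnected, and hence a Cantor set.

(ii). An invariant measure on $X$ pushes forward to $Y$. Conversely, if $Y$ has an invariant probability measure, then so does each $X_n$, by Lemma~\ref{lm:borel}. The sets of these measures form an inverse system of non-empty compact spaces. A point in its limit defines an invariant probability measure on $X$.

(iii). Suppose that the inequality holds. The sets $U_j$ and the finitely many pieces that witness the inequality are preimages of clopen subsets of some $X_n$. The inequality and the thinness of the $U_j$ amount to finitely many statements of the form $\pi_n^{-1}(C)=\emptyset$, where $C\subseteq X_n$ is a Boolean combination of translates of these subsets and of $V\times Z(W_n)$. Now $\pi_n(X)$ is the intersection of the decreasing sequence of images of $X_l$ in $X_n$, $l\ge n$. By compactness, each such $C$ has empty preimage in $X_l$ when $l$ is large. The inequality and the thinness then hold for the preimages in $X_l$. This contradicts Proposition~\ref{prop:obstruction}.
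\end{proof}

\begin{corollary}\label{cor:failure}
Let $X$ be as in Theorem~\ref{thm:extension}.
\begin{enumerate}
\item Every clopen subset of $X$ of sufficiently small diameter is finite.
\item $S(X,G)$ is not almost unperforated, and the action does not have comparison.
\item There is a non-empty clopen set $U\subseteq X$ such that $[\widetilde V]\not\le[U]$ for every non-empty clopen set $V\subseteq Y$, and such that
$$\mu(U)\ge 1-\Big(\frac{2m}{2m+1}\Big)^k$$
for every invariant probability measure $\mu$ on $X$.
\end{enumerate}
\end{corollary}

\begin{proof}
Each $d_j$ has infinite order, since it is conjugate to an element of $\cB$. As the action is free and $X$ is compact, every set of sufficiently small diameter is $d_1$-thin. Let $U$ be a non-empty $d_1$-thin clopen set. Theorem~\ref{thm:extension}(iii), with $U_2=\dots=U_k=\emptyset$, gives $[\widetilde V]\not\le[U]$ for every non-empty clopen set $V\subseteq Y$.

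(i). If $[U]+[U']\le[U]$ and $U'\ne\emptyset$, then $n[U']\le[U]$ for all $n$. By minimality $[X]\le[U]$, which is excluded by taking $V=Y$.

(ii). Choose $n$ with $[X]\le n[U]$. The orbits in $Y$ are infinite, so there is a non-empty clopen set $V\subseteq Y$ with $n+1$ pairwise disjoint translates. Then $(n+1)[\widetilde V]\le[X]\le n[U]$. In particular $\mu(\widetilde V)<\mu(U)$ for all invariant probability measures $\mu$. But $[\widetilde V]\not\le[U]$.

(iii). Put $B_0=X$. For $j=1,\dots,k$, apply Lemma~\ref{lm:greedy}(i) to $B_{j-1}$ and the window $\{d_j^p:|p|\le m\}$. This gives a $d_j$-thin clopen set $U_j\subseteq B_{j-1}$, of which $2m+1$ translates cover $B_{j-1}$. Put $B_j=B_{j-1}\setminus U_j$. Then $\mu(B_j)\le\frac{2m}{2m+1}\mu(B_{j-1})$ for every invariant $\mu$. The set $U=X\setminus B_k$ has the required measure, and $[U]=[U_1]+\dots+[U_k]$.
\end{proof}

\section{Pure infiniteness of the crossed product}\label{sec:pi}

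Let $\pi\colon X\to Y$ be as in Theorem~\ref{thm:extension}. We write $u_g$ for the canonical unitaries in $C(X)\rtimes_rG$, and regard $C(Y)$ as a subalgebra of $C(X)$. The \emph{support} of a finite sum $\sum_g f_gu_g$ is the set of $g$ with $f_g\ne0$. Elements supported in $N$ commute with $C(Y)$. The group $G/N$ is infinite, so the basis $\cB$ is infinite as well.

The next lemma is the estimate of Powers, \cite{Pow}, with coefficients.

\begin{lemma}\label{lm:powers}
Let $x\in\cB$, and let $N_0$ be the subgroup generated by $\cB\setminus\{x\}$. If $a_1,\dots,a_L\in C(X)\rtimes_rG$ are finite sums supported in $N_0\setminus\{e\}$, then
$$\Big\|\sum_{l=1}^Lu_x^{-l}a_lu_x^l\Big\|\le2\sqrt L\,\max_l\|a_l\|.$$
\end{lemma}

\begin{proof}
The norm can be computed in a regular representation of $C(X)\rtimes_rN$ on $\ell^2(N,H)$, where $C(X)$ acts diagonally and $N$ acts by left translation. Let $P_l$ be the set of reduced words that begin with $x^{-l}$ followed by a letter other than $x^{\pm1}$. These sets are pairwise disjoint. Let $p_l$ be the corresponding projections.

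If $g\notin P_l$, then $x^lg$ is trivial or begins with $x^{\pm1}$. Hence $x^{-l}nx^lg\in P_l$ for all $n\in N_0\setminus\{e\}$. So $b_l=u_x^{-l}a_lu_x^l$ satisfies $(1-p_l)b_l(1-p_l)=0$, and
$$\sum_lb_l=\sum_lp_lb_l+\sum_l(1-p_l)b_lp_l.$$
The $p_l$ are pairwise orthogonal, so each of the two sums on the right has norm at most $\sqrt L\max_l\|a_l\|$.
\end{proof}

\begin{proposition}\label{prop:cuntz}
For each non-empty clopen set $U\subseteq X$ there are a non-empty clopen set $V\subseteq Y$ and an integer $L\ge1$ with the following property. If $V_0\subseteq Y$ is clopen and $L[V_0]\le[V]$ in $S(Y,G)$, then $1_{\widetilde V_0}$ is equivalent in $C(X)\rtimes_rG$ to a subprojection of $1_U$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:extension}(i) and compactness, there are a non-empty clopen set $V\subseteq Y$, a finite set $D\subseteq N$, and a clopen partition $(B_n)_{n\in D}$ of $\widetilde V$ with $n.B_n\subseteq U$. Put $w=\sum_{n\in D}u_n1_{B_n}$. Then $1_Uw=w$ and
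$$w^*w=1_{\widetilde V}+a,\qquad a=\sum_{n\ne n'}1_{B_n}u_{n^{-1}n'}1_{B_{n'}}.$$
The element $a$ is supported in $N\setminus\{e\}$. Choose $L>16\|a\|^2$.

Suppose that $L[V_0]\le[V]$, and put $q=1_{\widetilde V_0}$. For $l=1,\dots,L$ there are a finite clopen partition $(C_{l,i})_i$ of $V_0$ and elements $g_{l,i}\in G$, such that all the sets $g_{l,i}.C_{l,i}$ are pairwise disjoint subsets of $V$. Put
$$v_{l,i}=u_{g_{l,i}}1_{\widetilde C_{l,i}},\qquad v_l=\sum_iv_{l,i}.$$
The range projections of the $v_{l,i}$ are pairwise orthogonal and lie under $1_{\widetilde V}$. They belong to $C(Y)$, and so they commute with $a$. It follows that $v_l^*w^*wv_{l'}=0$ for $l\ne l'$, and that $v_l^*w^*wv_l=q+a_l$, where
$$a_l=v_l^*av_l=\sum_iv_{l,i}^*av_{l,i}.$$
Since $N$ is normal, $a_l$ is a finite sum supported in $N\setminus\{e\}$. Moreover $a_l=qa_lq$ and $\|a_l\|\le\|a\|$.

Choose $x\in\cB$ that does not occur in any element of the supports of $a_1,\dots,a_L$, and put
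$$v=\frac1{\sqrt L}\sum_{l=1}^Lwv_lu_x^l.$$
As $u_x$ commutes with $q$, we have $v=1_Uvq$ and
$$v^*v=q+\frac1L\sum_{l=1}^Lu_x^{-l}a_lu_x^l.$$
Lemma~\ref{lm:powers} gives $\|v^*v-q\|\le2\|a\|/\sqrt L<1/2$. Thus $v^*v$ is invertible in the corner defined by $q$. The element $v(v^*v)^{-1/2}$ is a partial isometry with source projection $q$ and with range projection under $1_U$.
\end{proof}

\begin{corollary}\label{cor:pi}
Suppose that $L[Y]\le[V]$ for every $L\ge1$ and every non-empty clopen set $V\subseteq Y$. Then $C(X)\rtimes_rG$ is simple and purely infinite.
\end{corollary}

\begin{proof}
The crossed product is simple because the action is free and minimal, \cite{AS}. It is infinite dimensional, so it has no characters. Write $\precsim$ for Cuntz subequivalence, and let $b$ be a non-zero positive element. By \cite[Lemma 3.2]{RS}, which does not require exactness, there is a non-zero positive $f\in C(X)$ with $f\precsim b$. Choose a non-empty clopen set $U$ on which $f$ is strictly positive. Proposition~\ref{prop:cuntz}, with $V_0=Y$, gives $1\precsim1_U\precsim f\precsim b$. Hence every positive element is Cuntz subequivalent to $b$. This is pure infiniteness in the sense of \cite{KR}.
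\end{proof}

\section{Actions of acylindrically hyperbolic groups}\label{sec:ah}

A group is \emph{acylindrically hyperbolic} if it has a non-elementary acylindrical action on a Gromov hyperbolic space. The class contains the non-elementary hyperbolic groups, the mapping class groups of closed orientable surfaces of positive genus, the groups $\mathrm{Out}(F_n)$ for $n\ge2$, and the non-cyclic directly indecomposable right-angled Artin groups, see \cite{Osin}. Such a group $G$ has a largest finite normal subgroup $K(G)$.

We need only the following consequence of the theory. By \cite[Theorem 1.2]{Osin} and \cite[Theorem 6.14]{DGO}, there is a hyperbolically embedded subgroup $H$ of the stated form. Part (i) is then contained in \cite[Theorem 2.27]{DGO}, and part (ii) is the Cohen--Lyndon theorem of \cite[Theorem 2.5]{Sun}.

\begin{theorem}[Dahmani--Guirardel--Osin, Sun]\label{thm:filling}
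Let $G$ be acylindrically hyperbolic, and let $r\ge2$. There are a subgroup $H=F\times K$ of $G$, with $F$ free of rank $r$ and $K\cong K(G)$, and a finite set $\Phi\subseteq H\setminus\{e\}$ with the following property. If $R$ is a normal subgroup of $H$ that is disjoint from $\Phi$, and $N$ is the normal closure of $R$ in $G$, then
\begin{enumerate}
\item $N\cap H=R$,
\item there is a set $S$ of representatives for the left cosets of $HN$ in $G$ such that $N$ is the free product of the subgroups $sRs^{-1}$, $s\in S$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lm:system}
Let $G$ be acylindrically hyperbolic, and put $m=|K(G)|$. For each $k\ge1$ there is a Cohen--Lyndon system $(d_1,\dots,d_k)$ of multiplicity $m$ in $G$, whose normal closure $N$ has non-amenable quotient $G/N$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:filling} with $r=k+2$. Let $a,b,c_1,\dots,c_k$ be a basis of $F$, and put $F_0=\langle a,b\rangle$. There is a retraction $\rho\colon F\to F_0$ whose kernel $R$ is disjoint from $\Phi$. This is a standard consequence of Baumslag's lemma, \cite{Bau}: one eliminates the $c_j$ one at a time, sending each to a high power of an element that commutes with none of the non-trivial coefficients in the finitely many words to be preserved.

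Put $d_j=c_j\rho(c_j)^{-1}$. Then $a,b,d_1,\dots,d_k$ is a basis of $F$, and $\rho$ is the projection of $F_0*\langle d_1,\dots,d_k\rangle$ onto its first factor. So $R$ is free on the elements $fd_jf^{-1}$, where $f\in F_0$ and $1\le j\le k$. It is normal in $H$, because $K$ commutes with $F$. Its normal closure $N$ in $G$ is the normal closure of $d_1,\dots,d_k$. By Theorem~\ref{thm:filling}(ii), $N$ is free on the elements
$$(sf)\,d_j\,(sf)^{-1},\qquad s\in S,\quad f\in F_0,\quad 1\le j\le k,$$
and these are distinct for distinct triples $(s,f,j)$.

By Theorem~\ref{thm:filling}(i) we have $HN/N\cong H/R\cong F_0\times K$. In particular $G/N$ is non-amenable. Moreover the products $sf\kappa$, with $s\in S$, $f\in F_0$ and $\kappa\in K$, form a transversal $T$ for $N$ in $G$. As $K$ commutes with each $d_j$, the map $(j,t)\mapsto td_jt^{-1}$ is $m$-to-one onto the basis above.
\end{proof}

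It remains to choose $Y$. The following lemma is proved by the method of \cite[Section 6]{RS}; compare also \cite[Proposition 3.4]{Mel}.

\begin{lemma}\label{lm:base}
Every non-amenable group $Q$ has a free minimal Cantor $Q$-space $Y$ such that $L[Y]\le[V]$ for every $L\ge1$ and every non-empty clopen set $V\subseteq Y$.
\end{lemma}

\begin{proof}
Let $M$ be a minimal closed invariant subset of $\beta Q$. For each $q\ne e$, the group $Q$ can be partitioned into three sets, each disjoint from its translate by $q$, \cite[Lemma 6.1]{RS}. Hence $M$ has a clopen partition with the same property.

Let $V\subseteq M$ be non-empty and clopen, and let $L\ge1$. Choose $E_0\subseteq Q$ with $\overline{E_0}\cap M=V$, and a finite set $F\subseteq Q$ with $e\in F$ and $F.V=M$. Then $E=E_0\cup(Q\setminus FE_0)$ satisfies $\overline E\cap M=V$ and $FE=Q$. As $Q$ is non-amenable, there is a finite set $S\subseteq Q$ with $|SA|\ge L|F||A|$ for all finite sets $A\subseteq Q$. It follows that
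$$|F^{-1}SA\cap E|\ge|SA|/|F|\ge L|A|.$$
Hall's marriage theorem gives an injection $\iota\colon Q\times\{1,\dots,L\}\to E$ with $\iota(q,l)\in F^{-1}Sq$. Partition each copy of $Q$ according to the value of $\iota(q,l)q^{-1}$, take closures in $\beta Q$, and intersect with $M$. This shows that $L[M]\le[V]$.

Start with the clopen partitions from the first paragraph. Repeatedly pass to the generated $Q$-invariant Boolean algebra, and add pieces that witness $L[M]\le[V]$ for all $L$ and all of its non-empty members $V$. The union of this sequence is a countable invariant Boolean algebra. Its Stone space $Y$ is a metrizable factor of $M$. It is minimal and free, hence a Cantor set, and it satisfies the required inequalities.
\end{proof}

\begin{theorem}\label{thm:main}
Let $G$ be a countable acylindrically hyperbolic group.
\begin{enumerate}
\item There is a free minimal action of $G$ on the Cantor set $X$, without invariant probability measures, such that $C(X)\rtimes_rG$ is simple and purely infinite, while every clopen set of sufficiently small diameter is finite. In particular, there are clopen sets $U$ that are not paradoxical although $1_U$ is properly infinite.
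\item For each $\varepsilon>0$ there are a free minimal action of $G$ on the Cantor set $X$ that has an invariant probability measure, and non-empty clopen sets $U,U'\subseteq X$, such that
$$\mu(U')<\varepsilon,\qquad\mu(U)>1-\varepsilon$$
for all invariant probability measures $\mu$, and $[U']\not\le[U]$. One can also arrange that $1_{U'}$ is equivalent to a subprojection of $1_U$ in $C(X)\rtimes_rG$.
\end{enumerate}
In both cases the action does not have comparison, and its type semigroup is not almost unperforated.
\end{theorem}

\begin{proof}
(i). Apply Lemma~\ref{lm:system} with $k=1$, and let $Y$ be the $G/N$-space given by Lemma~\ref{lm:base}. It has no invariant probability measure, since $2[Y]\le[Y]$. Let $X$ be given by Theorem~\ref{thm:extension}. The claims follow from part (ii) of that theorem and from Corollaries~\ref{cor:failure}(i) and \ref{cor:pi}. Here we use that every non-zero projection in a purely infinite \Cs{} is properly infinite, \cite{KR}.

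(ii). Put $m=|K(G)|$, and choose $k$ with $(2m/(2m+1))^k<\varepsilon$. Apply Lemma~\ref{lm:system} with this $k$. By a theorem of Elek, \cite{Elek}, the infinite group $G/N$ has a free minimal Cantor space $Y$ with an invariant probability measure. Let $X$ be given by Theorem~\ref{thm:extension}, and let $U$ be as in Corollary~\ref{cor:failure}(iii).

Let $V$ and $L$ be associated with $U$ by Proposition~\ref{prop:cuntz}. Each orbit in $Y$ meets $V$ in infinitely many points. Hence a sufficiently small clopen neighbourhood $V_0$ of any given point of $Y$ has more than $\max\{L,1/\varepsilon\}$ pairwise disjoint translates inside $V$. The set $U'=\widetilde V_0$ has the required properties.

The last statement is Corollary~\ref{cor:failure}(ii).
\end{proof}

\begin{remark}
When $G$ is exact, for instance hyperbolic, the action in Theorem~\ref{thm:main}(i) satisfies the standing assumptions of \cite[Theorem 5.4]{RS}. Conditions (iii), (iv) and (v) of that theorem hold, while (i) and (ii) fail. So almost unperforation cannot be omitted there, even for free minimal actions.

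The actions constructed here are never amenable. Indeed, $N$ fixes every point of $Y$, so the proof of Theorem~\ref{thm:extension}(ii) shows that the non-amenable group $N$ preserves a probability measure on $X$. This is consistent with the positive results of \cite{GGKN} and \cite{ET}.
\end{remark}

The type semigroup in Theorem~\ref{thm:main}(i) contains both non-zero finite elements and properly infinite elements. By Corollary~\ref{cor:pi}, this behaviour does not pass to the crossed product. We have therefore not decided whether the reduced crossed product of a free minimal Cantor action of an arbitrary countable group must be stably finite or purely infinite. Nor have we decided whether the small clopen sets in Theorem~\ref{thm:main}(i) are paradoxical with Borel pieces, since the compactness argument in the proof of Theorem~\ref{thm:extension}(iii) applies only to clopen ones.

\end{document}
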